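\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propose}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title[Determinantal multiples]{Determinantal multiples of stable and hyperbolic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

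\begin{abstract}
We show that the Christoffel--Darboux formula behind And\^o's inequality
survives in any number of variables, even with singularities on the torus,
once a multiplier is allowed. The reason is that a polynomial whose zeros in
the closed polydisk all lie on the torus divides $\det(I-KZ)$ for some
contraction $K$. The same method shows that every hyperbolic polynomial,
however singular, divides the determinant of a definite symmetric pencil. It
also proves the generalized Lax conjecture for every hyperbolicity cone with
smooth boundary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Prelude}

A polynomial without zeros in the bidisk satisfies a sums of squares
identity. Cole and Wermer \cite{CW} showed that this identity is equivalent
to And\^o's inequality, and Geronimo and Woerdeman \cite{GW} found it as a
Christoffel--Darboux formula. Knese \cite{Knese} derived it from the
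reproducing kernels of Bernstein--Szeg\H{o} measures and raised the problem
of understanding three variables, where it is false.

The theme of this paper is that a multiplier restores the identity, as it
does in Hilbert's seventeenth problem. This was known for polynomials with no
zeros on the closed polydisk. The difficulty comes from zeros on the torus,
near which the zero set can be very singular. We treat them by constructing
positive kernels on a resolution of the zero set.

The method has a consequence that can be stated with no function theory. A
homogeneous polynomial $h\in\R[x_1,\dots,x_n]$ is \emph{hyperbolic} with
respect to $e\in\R^n$ if $h(e)\ne0$ and $t\mapsto h(x+te)$ has only real
zeros for each $x\in\R^n$. Its \emph{hyperbolicity cone} $\Lambda$ is the
component of $\R^n\setminus\{h=0\}$ containing $e$. By G\aa rding's theorem
\cite{Garding}, $\Lambda$ is convex and $h$ is hyperbolic with respect to
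each of its points. We say that $\Lambda$ has \emph{smooth boundary} if the
square-free part of $h$ has nonzero gradient on
$\partial\Lambda\setminus\{0\}$.

\begin{theorem}\label{thm:lax}
Let $h$ be a hyperbolic polynomial with hyperbolicity cone $\Lambda$.
\begin{enumerate}
\item For every compact set $C\subset\Lambda$ there is a real symmetric
pencil $A(x)=x_1A_1+\dots+x_nA_n$, positive definite on $C$, such that $h$
divides $\det A(x)$.
\item If $\Lambda$ has smooth boundary, the pencil can be chosen so that
\[
\Lambda=\{x\in\R^n: A(x)\text{ is positive definite}\}.
\]
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:hyp}. For $n=3$, Lax \cite{Lax} conjectured
that $h$ is itself such a determinant, up to a constant. This follows from
the work of Helton and Vinnikov \cite{HV,LPR}. In more variables Br\"and\'en
\cite{Branden} showed that even a power of $h$ need not be one. The
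conclusion of (2), asserted for all $h$, is known as the \emph{generalized
Lax conjecture}.

The closest earlier results known to us are the following. Kummer
\cite{Kummer} proved that $h$ has a definite determinantal multiple if its
projective zero set has no real singular points, with no control on the size
of the resulting cone. Netzer and Sanyal \cite{NS} proved that a
hyperbolicity cone with smooth boundary is a linear \emph{projection} of a
cone defined by a linear matrix inequality. Part (1) removes Kummer's
hypothesis, and part (2) removes the projection. In (2), $h$ may have
arbitrary singularities away from $\partial\Lambda$.

\subsection{Notation at a glance}

\[
\begin{aligned}
\D,\ \T &= \text{the open unit disk and the unit circle}\\
d &= \text{the number of variables on the polydisk, } d\ge2\\
Z &= \diag(z_1I_{m_1},\dots,z_dI_{m_d})\text{ for some }
 \mathbf m=(m_1,\dots,m_d)\\
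\tilde f(z) &= z^{\mathbf m}\,\overline{f(1/\bar z_1,\dots,1/\bar z_d)}
 = \text{the reflection of $f$ at degree }\mathbf m\\
|F| &= \text{the Euclidean norm of a vector } F\\
u\cdot v &= \textstyle\sum_j u_jv_j\quad\text{(no conjugation)}\\
\PP^r &= \text{complex projective space}
\end{aligned}
\]
A \emph{form} is a holomorphic homogeneous polynomial. In contrast with
\cite{Knese}, a \emph{stable} polynomial is one with no zeros in the
\emph{open} polydisk $\D^d$.

\subsection{Stable polynomials and determinants}

If $K$ is a contractive matrix, then $\det(I-KZ)$ is stable, and so is each
of its factors. We prove a converse for the following class.

\begin{definition}
A polynomial $p\in\C[z_1,\dots,z_d]$ is \emph{face-stable} if it has no zeros
in $\overline\D^d\setminus\T^d$.
\end{definition}

By Hurwitz's theorem, a stable polynomial fails to be face-stable only if it
vanishes on a whole coordinate circle in $\T^d$. In particular, every stable
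polynomial with finitely many zeros on $\T^d$ is face-stable. When $d=2$ the
definition excludes only factors $z_j-\alpha$ with $|\alpha|=1$.

\begin{theorem}\label{thm:det}
Every face-stable polynomial divides $\det(I-KZ)$ for some $\mathbf m$ and
some contraction $K$.
\end{theorem}

For polynomials with no zeros on all of $\overline\D^d$, this is a theorem of
Grinshpan, Kaliuzhnyi-Verbovetskyi, Vinnikov and Woerdeman \cite{GKVVW}.
Their theorem applies to $p(rz)$ for $r<1$, but it gives no bound on the size
of $K$ as $r\nearrow1$, so one cannot pass to the limit.

\subsection{And\^o, Artin, and Christoffel--Darboux}

Here is the $d$-variable form of the Cole--Wermer theorem.

\begin{theorem}\label{thm:CD}
Let $p$ be face-stable. There are a stable polynomial $q$, a degree
$\mathbf m$, and vectors of polynomials $F_1,\dots,F_d$ such that $f=pq$ has
degree at most $\mathbf m$ and
\begin{equation}\label{eq:CD}
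|f(z)|^2-|\tilde f(z)|^2=\sum_{j=1}^d(1-|z_j|^2)\,|F_j(z)|^2,
\qquad z\in\C^d.
\end{equation}
Consequently, for each rational inner function $\phi$ with face-stable
denominator there is a rational inner function $\psi$ such that
$\|(\phi\psi)(T)\|\le1$ for all commuting $d$-tuples $T$ of strict
contractions.
\end{theorem}

For $d\ge3$ the factor $\psi$ cannot be dropped. Otherwise Rudin's
approximation theorem \cite[Theorem 5.5.1]{Rudin} would give von Neumann's
inequality in $d$ variables, contradicting Varopoulos \cite{Var}.

The proofs have three steps. We solve a linear equation near each point of a
resolution of the zero set. We patch the local solutions into a positive
global one. Finally, a theorem of Quillen turns positivity into sums of
squares. The first step, Proposition \ref{prop:key}, is the heart of the
paper.

Two of the ideas have precedents. Kurdyka and Paunescu \cite{KP} used
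blow-ups to make the roots of hyperbolic polynomials analytic, and Varolin
\cite{Varolin} combined blow-ups with theorems of Quillen type.

\section{Hermitian Kernel Calculus}\label{sec:kernel}

In this section $Y\subset\PP^r$ is a connected smooth projective variety,
with homogeneous coordinates $\zeta=(\zeta_0,\dots,\zeta_r)$ and any
Riemannian distance.

A \emph{kernel of degree $k$} is a real-valued polynomial
$f(\zeta,\bar\zeta)$, homogeneous of degree $k$ in each of $\zeta$ and
$\bar\zeta$, viewed as a function on the cone over $Y$. Let $b(\zeta)$ be a
column vector listing a basis for the forms of degree $k$ restricted to this
cone. The vectors $b(\zeta)$ are nonzero for $\zeta\ne0$, and they span the
whole space as $\zeta$ runs over any nonempty open subset of the cone.

Each kernel equals $b^*Gb$ for a Hermitian matrix $G$, which is unique by
polarization. We call $G$ the \emph{Gram matrix} of $f$. It is positive
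semidefinite exactly when $f=|F|^2$ for a vector of forms $F$. It is positive
definite exactly when, in addition, the entries of $F$ span the restricted
forms of degree $k$. Both properties persist when $f$ is multiplied by
$|\zeta|^2$.

\begin{theorem}[Quillen \cite{Quillen}, Catlin--D'Angelo \cite{CD}]\label{thm:Q}
Let $H(\zeta,\bar\zeta)$ be a Hermitian matrix of polynomials on $\C^{r+1}$,
all homogeneous of degree $k$ in each of $\zeta$ and $\bar\zeta$. If $H$ is
positive definite for $\zeta\ne0$, then for all large $N$ there is a matrix
of forms $F$ with $|\zeta|^{2N}H=F^*F$.
\end{theorem}

Applying this to $H-\varepsilon|\zeta|^{2k}I$ for small $\varepsilon>0$ gives
\begin{equation}\label{eq:strict}
|\zeta|^{2N}H=F^*F+\varepsilon|\zeta|^{2(N+k)}I.
\end{equation}
We need a version on $Y$ that tolerates one zero.

\begin{propose}\label{prop:Q}
Let $f=b^*Gb$ be a kernel.
\begin{enumerate}
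\item If $f>0$ on $Y$, then for large $N$ the Gram matrix of $|\zeta|^{2N}f$
is positive definite.
\item Suppose that $Gb(y_0)=0$ for some $y_0\in Y$, and that
$f\ge c\dist(\cdot,y_0)^2$ for $|\zeta|=1$, with $c>0$. Then for large $N$
the Gram matrix of $|\zeta|^{2N}f$ is positive semidefinite, with a one
dimensional null space.
\end{enumerate}
\end{propose}

\begin{proof}
We use the following consequence of compactness. If $H$ and $R\ge0$ are
continuous Hermitian matrix functions on the unit sphere, and $H$ is positive
definite on $\ker R$ at each point, then $H+tR>0$ for large $t$. Terms of
different degrees are padded with powers of $|\zeta|^2$ before they are
added. Let $g_l$ be forms generating the ideal of $Y$.

(1) For large $t$, the polynomial $f+t\sum|g_l|^2$ is positive on the sphere.
Apply \eqref{eq:strict} and restrict to $Y$.

(2) After a unitary change of coordinates, $y_0=[1:0:\dots:0]$. Let $\zeta'$
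be the column $(\zeta_1,\dots,\zeta_r)$. Since $Gb(y_0)=0$, the kernel $f$ is
a Hermitian combination of forms that vanish at $y_0$. Hence
$f=\zeta'^*H\zeta'$ for a bihomogeneous Hermitian matrix $H$. Write
$g_l=\gamma_l\zeta'$, with $\gamma_l$ a row of forms, and put
\[
R=\sum_l\gamma_l^*\gamma_l+|\zeta'|^2I-\zeta'\zeta'^*\ \ge0.
\]
Then $\zeta'^*R\zeta'=0$ on $Y$.

At points outside $Y$ the matrix $R$ is positive definite. At points of
$Y\setminus\{y_0\}$ its null space is $\C\zeta'$, and $H$ is positive there
because $f>0$. At $y_0$ its null space is the tangent space of $Y$, and $H$
is positive definite there because $f\ge c\dist(\cdot,y_0)^2$. So
\eqref{eq:strict} applies to $H+tR$, and on $Y$ we get
\[
|\zeta|^{2N}f=|F\zeta'|^2+\varepsilon|\zeta|^{2N'}|\zeta'|^2.
\]
The forms appearing on the right span exactly the forms of their degree that
vanish at $y_0$. This is a subspace of codimension one.
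\end{proof}

Next we pass from local to global. Let $\cR$ be the ring of functions $f/f_0$
on $Y$, where $f$ and $f_0$ are kernels of the same degree and $f_0>0$. This
is the ring of regular functions on $Y$ regarded as a nonsingular real
algebraic variety. By the Stone--Weierstrass theorem it is dense in
$C(Y,\R)$.

If $\pi:Y\to\PP^{n-1}$ is a morphism and $x\in\C^n$ represents $\pi(y)$, then
\begin{equation}\label{eq:regular}
\text{the entries of } xx^*/|x|^2\text{ have real and imaginary parts in }\cR.
\end{equation}
Indeed, this matrix is $\sum F_lF_l^*/\sum|F_l|^2$, where the $F_l$ are
finitely many vectors of forms of a single degree that represent $\pi$ and
have no common zero on $Y$.

Fix a matrix $B$ over $\cR$ with $m$ columns, and consider the system $Bu=0$.
A \emph{global solution} is a solution $u\in\cR^m$. A \emph{local solution at
$y$} is a solution which is a germ at $y$ of a real-analytic map $Y\to\R^m$.

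\begin{propose}\label{prop:local}
Let $y\in Y$.
\begin{enumerate}
\item Each local solution at $y$ agrees with some global solution to any
prescribed finite order at $y$.
\item Let $C\subset\R^m$ be compact and convex. Suppose that for each
$v\in C$ some local solution at $y$ has $u(y)\cdot v\ne0$. Then there is a
global solution such that, on a neighborhood of $y$, $u\cdot v\ge1$ for all
$v\in C$.
\end{enumerate}
\end{propose}

\begin{proof}
(1) The localization of $\cR$ at $y$ is a regular Noetherian local ring. Its
completion is the ring of formal power series in real local coordinates.
Localization and completion are flat, so the Taylor series of a local
solution is a finite sum $\sum a_lu_l$, with global solutions $u_l$ and
formal series $a_l$. Replace each $a_l$ by an element of $\cR$ that agrees
with it to high order.

(2) By (1), the values at $y$ of local solutions and of global solutions form
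the same subspace $W$ of $\R^m$. By hypothesis the orthogonal projection of
$C$ to $W$ omits $0$. The point of this projection nearest to $0$ has
positive inner product with all of $C$. Take a global solution with this
value at $y$ and rescale it.
\end{proof}

\begin{propose}\label{prop:patch}
Let $C\subset\R^m$ and $\rho:C\times Y\to[0,\infty)$. Assume that
\begin{enumerate}
\item each global solution $u$ satisfies $|u(y)\cdot v|\le c_u\,\rho(v,y)$ on
$C\times Y$, for some constant $c_u>0$;
\item each point of $Y$ has a neighborhood $U$ for which some global solution
satisfies $u(y)\cdot v\ge\rho(v,y)$ on $C\times U$.
\end{enumerate}
Then some global solution satisfies $u(y)\cdot v\ge\frac12\rho(v,y)$ on
$C\times Y$.
\end{propose}

\begin{proof}
Take a finite cover as in (2), with solutions $u_l$, and a subordinate
continuous partition of unity $\chi_l$. Then $\sum\chi_lu_l\cdot v\ge\rho$.
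Replace each $\chi_l$ by an element of $\cR$ within uniform distance
$(2\sum c_{u_l})^{-1}$ of it.
\end{proof}

When $C$ is compact and $\rho=1$, hypothesis (1) is automatic.

\section{Blowing Up}\label{sec:blow}

Let $M$ be a smooth projective variety defined over $\R$. We identify it with
its set of complex points and write $\kappa$ for its conjugation. The fixed
points of $\kappa$ are the \emph{real points}. A holomorphic germ at a real
point is \emph{real} if it takes real values at real points.

Let $X\subset M$ be an irreducible complex hypersurface. We call $X$
\emph{symmetric} if $\kappa X=X$. In either case $X\cup\kappa X$ is a reduced
hypersurface defined over $\R$, and we may resolve it.

\begin{theorem}[Hironaka \cite{Hironaka}; see Bierstone--Milman \cite{BM}]\label{thm:H}
There are blow-ups $\beta_i:M_{i+1}\to M_i$, $0\le i<L$, with $M_0=M$ and
with smooth $\kappa$-invariant centers $C_i$, such that the strict transforms
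$X_i$ of $X$ have the following properties.
\begin{enumerate}
\item $C_i$ lies in the singular locus of $X_i\cup\kappa X_i$, and the
multiplicity of $X_i\cup\kappa X_i$ is locally constant on $C_i$.
\item The exceptional locus of each map $M_i\to M$ is a simple normal
crossings divisor.
\item $X_L\cup\kappa X_L$ is smooth.
\end{enumerate}
\end{theorem}

Put $Y=X_L$, and let $\pi:Y\to X$ be the resulting birational morphism.
Multiplicity is additive and upper semicontinuous, so by (1) the multiplicity
of $X_i$ alone is locally constant on $C_i$.

We may blow up the components of a center one at a time, keeping conjugate
components together. Then each $C_i$ is either connected or a disjoint union
of two conjugate components. A center of the second kind has no real points.
A connected center is irreducible and invariant, so
\begin{equation}\label{eq:both}
C_i\text{ connected}\quad\Longrightarrow\quad C_i\subset X_i\cap\kappa X_i.
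\end{equation}

When $X$ is not symmetric we need two more pieces of bookkeeping. Let $E_i$
be the exceptional divisor of $\beta_i$. Define effective divisors $\Phi_i$
on $M_i$ by $\Phi_0=0$ and
\[
\Phi_{i+1}=
\begin{cases}
\beta_i^*\Phi_i & \text{if $C_i$ is disconnected},\\
\beta_i^*\Phi_i-E_i & \text{if $C_i$ is connected, } C_i\subset\supp\Phi_i
 \ \ (\text{a \emph{down step}}),\\
\beta_i^*\Phi_i+E_i & \text{if $C_i$ is connected, } C_i\not\subset\supp\Phi_i
 \ \ (\text{an \emph{up step}}).
\end{cases}
\]
Let $S_i$ be the sum, over all up steps $j\ge i$, of the pullbacks of $E_j$
to $Y$. We write $\sigma_i$ for a local holomorphic equation of $S_i$. If $X$
is symmetric we put $\sigma_i=1$.

\begin{definition}
Let $P$ be a real point of $X_i$. An \emph{admissible triple}
$(x,\lambda,\varphi)$ at $P$ consists of real holomorphic coordinates
$(x,\lambda)$ on $M_i$ centered at $P$, with $\lambda$ a single variable, and
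a real germ $\varphi(x)$, subject to three conditions.
\begin{enumerate}
\item If $X$ is symmetric then $\varphi=0$. Otherwise $\varphi$ is a local
equation of $\Phi_i$.
\item $X_i$ does not contain the $\lambda$-axis.
\item There is a constant $c$ such that, near $P$,
\begin{equation}\label{eq:adm}
(x,\lambda)\in X_i,\ x\text{ real}\quad\Longrightarrow\quad
\Im\lambda=-\theta\varphi(x)\text{ for some }\theta\in[0,c].
\end{equation}
\end{enumerate}
\end{definition}

In such coordinates the reduced equation of $X_i$ can be taken to be a
Weierstrass polynomial
\[
W(x,\lambda)=\lambda^m+a_1(x)\lambda^{m-1}+\dots+a_m(x),\qquad a_j(0)=0.
\]
The next lemma is classical when all the roots are real.

\begin{lemma}\label{lem:mult}
The multiplicity of $X_i$ at $P$ is $m$.
\end{lemma}

\begin{proof}
We must show that $\alpha=\min_j(\ord a_j)/j$ is at least $1$. Suppose that
$\alpha<1$. Choose a real vector $\xi$ at which the lowest homogeneous parts
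of the nonzero $a_j$ do not vanish. As $s\searrow0$, the polynomials
$s^{-m\alpha}W(\pm s\xi,s^\alpha\lambda)$ converge to monic polynomials
$W_\pm(\lambda)$ different from $\lambda^m$.

By \eqref{eq:adm}, the roots of each limit lie in a closed half-plane bounded
by $\R$. Their sum is zero, because $\ord a_1>\alpha$. So they are real, and
they are not all zero. It follows that $m\ge2$ and that the coefficient of
$\lambda^{m-2}$ is negative in both $W_+$ and $W_-$. In particular
$\ord a_2=2\alpha<2$, so $\ord a_2=1$. But then these two coefficients have
opposite signs, a contradiction.
\end{proof}

Fix $y\in Y$, and let $P_i$ be its image in $M_i$. Let $\cA$ be the ring of
germs at $y$ of complex-valued real-analytic functions on $Y$. Functions on
$M_i$ are pulled back to $\cA$ without change of notation. We write $I(x)$
for the ideal of $\cA$ generated by the imaginary parts of the components of
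$x$.

\begin{propose}\label{prop:key}
Suppose that $P_i$ is real and that $(x,\lambda,\varphi)$ is admissible at
$P_i$. Then there is $w\in\cA$ with $w(y)>0$ such that
\begin{equation}\label{eq:key}
\Im\lambda+\varphi\,|\sigma_i|^2\,w\ \in\ I(x).
\end{equation}
\end{propose}

\begin{proof}
If $g(x)$ is a real germ, then $2\sqrt{-1}\,\Im g=g(x)-g(\bar x)\in I(x)$. So
neither admissibility nor \eqref{eq:key} is affected by a real change of the
coordinates $x$, or by subtracting from $\lambda$ a real germ $g(x)$ with
$g(0)=0$.

We use descending induction on $i$. If $i=L$, then $X$ is symmetric, since
otherwise $X_L$ and $\kappa X_L$ are disjoint and $X_L$ has no real point.
Lemma \ref{lem:mult} gives $m=1$. Thus $\lambda=-a_1(x)$ on $Y$, where $a_1$
is real by \eqref{eq:adm}, and \eqref{eq:key} follows.

Now let $i<L$. If $P_i\notin C_i$, then $\beta_i$ is an isomorphism near
$P_{i+1}$ and the induction hypothesis applies directly. So assume that
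$P_i\in C_i$. The center then has a real point, and is therefore connected.

\emph{Step 1: coordinates on the blow-up.}
By Lemma \ref{lem:mult}, $W$ vanishes to order $m$ at all points of $C_i$
near $P_i$. So $\partial_\lambda^{m-1}W=0$ on $C_i$, that is,
$m\lambda+a_1(x)=0$ there. Write $a_1=a+\sqrt{-1}\,b$ with real germs $a,b$.
Since $C_i$ is invariant, $m\lambda+a(x)=0$ and $b(x)=0$ on $C_i$. After the
changes of coordinates allowed above, we may assume that
\[
C_i=\{x_1=\dots=x_k=\lambda=0\},\qquad k\ge1.
\]

Vanishing to order $m$ along $C_i$ now means that
$a_j\in(x_1,\dots,x_k)^j$ for all $j$. Hence
$|\lambda|=O(\max_{l\le k}|x_l|)$ on $X_i$. After renumbering $x_1,\dots,x_k$,
the point $P_{i+1}$ therefore lies in the chart $(x',\lambda')$ given by
\[
x_1=x_1'=:t,\qquad x_l=tx_l'\ \ (2\le l\le k),\qquad
x_l=x_l'\ \ (l>k),\qquad \lambda=t\lambda'.
\]
In this chart $E_i=\{t=0\}$. The equation of $X_{i+1}$ is $W'=t^{-m}W$, which
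is monic of degree $m$ in $\lambda'$.

For any $g\in\cA$ we have $\Im(tg)=t\Im g+\bar g\Im t$. Since
$\Im t\in I(x)$, this gives
\begin{equation}\label{eq:transfer}
t\,I(x')\subset I(x),\qquad \Im\lambda\equiv t\Im\lambda',\qquad
t^2\equiv|t|^2,
\end{equation}
where the congruences are modulo $I(x)$.

\emph{Step 2: the condition \eqref{eq:adm} is inherited.}
Put $\varphi'=0$ if $X$ is symmetric. Otherwise put $\varphi'=\varphi/t$ at a
down step and $\varphi'=t\varphi$ at an up step, so that $\varphi'$ is a real
holomorphic equation of $\Phi_{i+1}$. We claim that for real $x'$ near any
real point lying over $x=0$, all the roots of $W'(x',\cdot)$ satisfy
\begin{equation}\label{eq:adm2}
\Im\lambda'=-\theta'\varphi'(x'),\qquad 0\le\theta'\le c'.
\end{equation}
As $W'$ is monic, its roots vary continuously, and it suffices to consider
$t\ne0$. The claim is then immediate in the symmetric case and at a down
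step.

Consider an up step. Summing \eqref{eq:adm} over the roots of $W(x,\cdot)$
gives $b=\varphi\sum\theta$ for real $x$. In particular
$|b|\le mc|\varphi|$ there. Each component of $\Phi_i$ through $P_i$ is
smooth, by Theorem \ref{thm:H}(2). It is also invariant, because it arises
from a center that contains a real point. So $\varphi$ is a unit times a
product of real germs with nonzero differentials. Dividing by these one at a
time, we see that $\gamma=b/\varphi$ is holomorphic.

Now $\gamma\ge0$ for real $x$. Also $\gamma$ vanishes on $C_i$, because $b$
does and $\varphi$ does not vanish identically there. A nonnegative smooth
function has zero gradient at its zeros, so for real $x$
\[
\gamma=O(x_1^2+\dots+x_k^2)=O(t^2).
\]
Where $\varphi\ne0$, each $\theta$ is at most $\gamma$. Where $\varphi=0$, we
may take $\theta=0$. Thus \eqref{eq:adm2} holds with $\theta'=\theta/t^2$.

\emph{Step 3: the conclusion one level up.}
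We claim that for some $w\in\cA$ with $w(y)>0$,
\begin{equation}\label{eq:key2}
\Im\lambda'+\varphi'\,|\sigma_{i+1}|^2\,w\ \in\ I(x').
\end{equation}
There are three cases.

If $x'(P_{i+1})$ is not real, then $I(x')=\cA$, and we take $w=1$.

If $P_{i+1}$ is real, then by Step 2 a real translate of
$(x',\lambda',\varphi')$ is admissible at $P_{i+1}$. The induction hypothesis
gives \eqref{eq:key2}.

Finally, suppose that $x'(P_{i+1})$ is real and $\lambda'(P_{i+1})$ is not.
By \eqref{eq:adm2}, at $P_{i+1}$ we have $\varphi'\ne0$ and
$-\Im\lambda'/\varphi'>0$. The conjugate point violates \eqref{eq:adm2}, so
$P_{i+1}\notin\kappa X_{i+1}$. By \eqref{eq:both}, no later connected center
contains an image of $y$. Hence $\sigma_{i+1}$ is a unit, and we take
$w=-\Im\lambda'/(\varphi'|\sigma_{i+1}|^2)$.

\emph{Step 4: descent.}
Multiply \eqref{eq:key2} by $t$ and use \eqref{eq:transfer} to get
\[
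\Im\lambda+t\varphi'\,|\sigma_{i+1}|^2\,w\ \in\ I(x).
\]
In the symmetric case and at a down step, $t\varphi'=\varphi$ and
$\sigma_i=\sigma_{i+1}$. At an up step,
$t\varphi'=t^2\varphi\equiv|t|^2\varphi$ and $\sigma_i=t\sigma_{i+1}$. In
every case we obtain \eqref{eq:key}. (A different choice of the local
equation $\sigma_i$ changes $w$ by a positive factor.)
\end{proof}

\section{Stable Polynomials on $\D^d$}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Factors of a face-stable polynomial are face-stable, and direct sums of
contractions multiply the determinants. So we may assume that $p$ is
irreducible.

Let $M=(\PP^1)^d$, with $\kappa(z)=(1/\bar z_1,\dots,1/\bar z_d)$. The Cayley
transform identifies $\kappa$ with the usual conjugation, and the set of real
points is $\T^d$. Let $X$ be the closure of $\{p=0\}$ in $M$. Take
$\pi:Y\to X$ as in Section \ref{sec:blow}, and embed $Y$ in some $\PP^r$. By
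\eqref{eq:regular}, the functions
\[
\delta_j=\frac{1-|z_j|^2}{1+|z_j|^2},\qquad 1\le j\le d,
\]
belong to $\cR$.

If $X$ is symmetric, put $\delta_0=0$. Otherwise put
$\delta_0=|G|^2/|\zeta|^{2k}$, where $G$ is a vector of forms of degree $k$
that generate the ideal sheaf of $S_0$. In the second case $\delta_0$ is
locally $|\sigma_0|^2$ times a positive real-analytic function. We look for a
strictly positive global solution of
\begin{equation}\label{eq:system}
u_0\delta_0+u_1\delta_1+\dots+u_d\delta_d=0.
\end{equation}

Let $C$ be the standard simplex in $\R^{d+1}$. By Propositions
\ref{prop:local}(2) and \ref{prop:patch}, it is enough to find, for each
$y\in Y$ and $v\in C$, a local solution at $y$ with $u(y)\cdot v>0$. Let
$P=\pi(y)$.

Suppose first that $P\notin\T^d$. By face-stability, $\delta_j(y)<0$ for some
$j\ge1$. If $\delta_0(y)=0$, then $\kappa P\in X$, either by symmetry or by
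\eqref{eq:both}. Face-stability at $\kappa P$ then gives $\delta_l(y)>0$ for
some $l\ge1$. So the numbers $\delta_0(y),\dots,\delta_d(y)$ always take both
signs, and \eqref{eq:system} has a strictly positive solution at the point
$y$. We extend it to a local solution by solving for $u_j$ and keeping the
other components constant.

Now suppose that $P\in\T^d$. Let $v'=(v_1,\dots,v_d)$, unless this vector is
zero, in which case let $v'=(1,\dots,1)$. Introduce real coordinates $\omega$
by $z_j=z_j(P)\exp(\sqrt{-1}\,\omega_j)$, so that
$\delta_j=\tanh(\Im\omega_j)$. Choose real linear coordinates $(x,\lambda)$
in $\omega$-space with $x(v')=0$ and $\lambda(v')=1$.

A point with $x$ real and $\Im\lambda>0$ lies in
$\overline\D^d\setminus\T^d$, so it is not in $X$. If $X$ is symmetric, the
same is true for $\Im\lambda<0$. Thus $(x,\lambda,\varphi)$ is admissible at
$P$, with $\varphi=0$ if $X$ is symmetric and $\varphi=1$ otherwise. Taking
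real parts in Proposition \ref{prop:key}, we get
\[
u_0\delta_0+\Im\lambda-\sum_l c_l\Im x_l=0,
\]
with real-valued analytic germs $u_0$ and $c_l$, and with $u_0(y)>0$. The
ratio $\Im\omega_j/\delta_j$ is analytic and equals $1$ at $P$. So this
identity is a local solution of \eqref{eq:system} with
$\sum_{j\ge1}u_j(y)v'_j=1$. Hence $u(y)\cdot v>0$.

We now have a strictly positive global solution. Clear its denominators, and
apply Proposition \ref{prop:Q}(1) to each component. Multiply
\eqref{eq:system} by $\prod_j(1+|z_j|^2)$ and a power of $|\zeta|^2$, and
dehomogenize. A product of squared norms is a squared norm, so we arrive at
\begin{equation}\label{eq:lurk}
\sum_{j=1}^d(|z_j|^2-1)\,|e_j|^2=|e_0|^2.
\end{equation}
Here the $e_j$ are vectors of rational functions on $Y$, and $e_j\not\equiv0$
for $j\ge1$.

Let $m_j$ be the length of $e_j$, and stack $e_1,\dots,e_d$ into a column
$\mathbf e$. Work on a connected open subset of $Y$ on which all these
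functions are holomorphic, $\mathbf e\ne0$, and $\pi$ is an isomorphism onto
its image. Polarizing \eqref{eq:lurk} shows that
$Z\mathbf e(y)\mapsto(\mathbf e(y),e_0(y))$ extends to an isometry on the
span of the vectors $Z\mathbf e(y)$. Let $K$ be its first component, extended
by zero on the orthogonal complement. Then $K$ is a contraction and
$KZ\mathbf e=\mathbf e$. So $\det(I-KZ)$ vanishes on a nonempty open subset
of $X$. Since $p$ is irreducible, it divides this determinant.
\end{proof}

When $X$ is symmetric we have $e_0=0$, so $K$ can be chosen to be unitary.

\section{Christoffel--Darboux Revisited}\label{sec:CD}

Grinshpan, Kaliuzhnyi-Verbovetskyi and Woerdeman \cite{GKW} showed that
$\tilde f/f$ satisfies von Neumann's inequality when $f=\det(I-KZ)$ with $K$
a contraction. We use their starting point, the Julia operator of $K$, and
give an argument that exhibits the squares.

\begin{proof}[Proof of Theorem \ref{thm:CD}]
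Write $f=\det(I-KZ)=pq$ as in Theorem \ref{thm:det}. Then $q$ is stable and
$\tilde f=\det(Z-K^*)$. Let $D=(I-K^*K)^{1/2}$ and $D_*=(I-KK^*)^{1/2}$. For
$z\in\D^d$ put
\[
H=(I-KZ)^{-1}D_*,\qquad \Theta=-K^*+DZH.
\]
We have $D\Theta=(Z-K^*)H$ and $\det D=\det D_*$. Hence
$\det\Theta=\tilde f/f$ when $\|K\|<1$, and by continuity for all
contractions $K$. The square block matrix in
\[
\begin{pmatrix}K&D_*\\ D&-K^*\end{pmatrix}
\begin{pmatrix}ZH\\ I\end{pmatrix}
=\begin{pmatrix}H\\ \Theta\end{pmatrix}
\]
is unitary. So, writing $h_l$ for the rows of $H$,
\[
Q:=I-\Theta^*\Theta=\sum_l(1-|Z_{ll}|^2)\,h_l^*h_l.
\]
Integrating the derivative of $\det(I-sQ)$ gives
\begin{equation}\label{eq:integral}
1-|\det\Theta|^2=\sum_l(1-|Z_{ll}|^2)\int_0^1h_l\adj(I-sQ)\,h_l^*\,ds.
\end{equation}

Now $I-sQ=G_s^*G_s$, where $G_s$ is obtained by stacking $\sqrt{1-s}\,I$ and
$\sqrt s\,\Theta$. The integrand in \eqref{eq:integral} equals
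$\det(G_s^*G_s+h_l^*h_l)-\det(G_s^*G_s)$. By the Cauchy--Binet formula, its
integral is a nonnegative combination of the squared moduli of determinants
whose rows are taken from $H$, $I$ and $\Theta$. Each such determinant has
the form $\det(R_0+R_1H)$ with polynomial matrices $R_0,R_1$, and
\[
f\cdot\det(R_0+R_1H)=\det\begin{pmatrix}I-KZ&-D_*\\ R_1&R_0\end{pmatrix}
\]
is a polynomial. Multiplying \eqref{eq:integral} by $|f|^2$ proves
\eqref{eq:CD}.

Polarize \eqref{eq:CD} and substitute a commuting tuple $T$ of strict
contractions, with adjoints on the left. This gives
$\tilde f(T)^*\tilde f(T)\le f(T)^*f(T)$, so $\|(\tilde f/f)(T)\|\le1$. A
rational inner function with denominator $p$ has the form
$\phi=cz^\alpha\tilde p/p$ with $|c|=1$ \cite[Theorem 5.2.5]{Rudin}. Take
$\psi=\tilde q/q$, with $q$ reflected at degree $\mathbf m-\deg p$. Then
$\phi\psi=cz^\alpha\tilde f/f$.
\end{proof}

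\section{Hyperbolic Polynomials}\label{sec:hyp}

Let $h$ be hyperbolic with respect to $e$. Let $g$ be an irreducible complex
factor of $h$, normalized by $g(e)=1$. For real $x$ the polynomial $g(x+te)$
is monic with real roots. So $g$ is real and hyperbolic, and its cone
contains $\Lambda$.

It suffices to find, for each such $g$, a Hermitian pencil $A$ with
$g\mid\det A$ and $A(e)>0$ which is positive definite on $C$ in part (1) of
Theorem \ref{thm:lax}, and positive semidefinite on $\overline\Lambda$ in
part (2). Indeed, take the direct sum over all factors, counted with
multiplicity, and replace it by the real symmetric pencil
$\left(\begin{smallmatrix}\Re A&-\Im A\\ \Im A&\Re A\end{smallmatrix}\right)$,
whose determinant is $(\det A)^2$. In part (2) this pencil is positive
definite on $\Lambda$, because $x\in\Lambda$ implies
$x-\varepsilon e\in\Lambda$ for small $\varepsilon>0$. Conversely, the set
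where it is positive definite is connected, contains $e$, and avoids
$\{h=0\}$.

If $g$ is linear we take $A=g$. From now on $\deg g\ge2$, which forces
$n\ge3$. Apply Section \ref{sec:blow} to the symmetric hypersurface
$X=\{g=0\}$ in $M=\PP^{n-1}$. The map $\pi:Y\to X$ is an isomorphism over the
smooth points of $X$. We study the system
\begin{equation}\label{eq:system2}
u(y)\cdot\mathbf x=0\quad\text{whenever $\mathbf x\in\C^n$ represents }\pi(y),
\end{equation}
where $u$ takes values in $\R^n$. By \eqref{eq:regular} it can be written as
a linear system over $\cR$.

Solutions of \eqref{eq:system2} produce pencils. Write a global solution over
a common positive denominator $f_0$, as $u_j=b^*A_jb/f_0$, and let
$A(x)=\sum x_jA_j$. Choose a representative $\mathbf x(\zeta)$ of
$\pi([\zeta])$ that is locally holomorphic. Polarizing \eqref{eq:system2}
gives $b(\omega)^*A(\mathbf x(\zeta))b(\zeta)=0$ for all $\omega$ near
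$\zeta$. The vectors $b(\omega)$ span, so
\begin{equation}\label{eq:null}
A(\mathbf x(\zeta))\,b(\zeta)=0.
\end{equation}
In particular $g$ divides $\det A$. It remains to arrange positivity.

Call a nonzero $v\in\R^n$ \emph{good} if, for every $a\in\R^n\setminus\R v$,
the polynomial $t\mapsto g(a+tv)$ is not identically zero and has only real
zeros. Every point of the hyperbolicity cone of $g$ is good.

\begin{lemma}\label{lem:good}
If $v$ is good and $\pi(y)\ne[v]$, then \eqref{eq:system2} has a local
solution at $y$ with $u(y)\cdot v=1$.
\end{lemma}

\begin{proof}
Suppose that $\pi(y)=[\mathbf x]$ is not real. The real plane spanned by
$\Re\mathbf x$ and $\Im\mathbf x$ does not contain $v$. Otherwise we would
have $[\mathbf x]=[a+tv]$ with $a$ real and $t$ not real. This plane varies
analytically near $y$, so we may take for $u$ a multiple of the projection of
$v$ to its orthogonal complement.

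Suppose that $\pi(y)=[a]$ is real. Extend $a,v$ to a basis
$a,v,v_1,\dots,v_{n-2}$ of $\R^n$, and use the coordinates
$[a+\lambda v+\sum x_lv_l]$. Since $v$ is good, $(x,\lambda,0)$ is
admissible. Proposition \ref{prop:key} gives real-valued analytic germs $c_l$
with $\Im\lambda=\sum c_l\Im x_l$. Define $u$ by
\begin{equation}\label{eq:u}
u\cdot v=1,\qquad u\cdot v_l=-c_l,\qquad u\cdot a=\sum_l c_lx_l-\lambda.
\end{equation}
The last expression is real, so $u$ is a local solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lax}(1)]
We may enlarge $C$ to a convex polytope in $\Lambda$ that contains $e$. Lemma
\ref{lem:good} and Propositions \ref{prop:local}(2) and \ref{prop:patch} give
a global solution with $u\cdot v>0$ on $Y$ for all $v\in C$. Multiply its
numerators and denominator by $|\zeta|^{2N}$. By Proposition
\ref{prop:Q}(1), for large $N$ the associated pencil is positive definite at
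each vertex of $C$, and hence on $C$.
\end{proof}

For part (2), assume that $\Lambda$ has smooth boundary, and let $h_0$ be the
square-free part of $h$, with $h_0(e)=1$. Near a point
$a\in\partial\Lambda\setminus\{0\}$, the cone $\Lambda$ coincides with
$\{h_0>0\}$ and its boundary coincides with $\{h_0=0\}$. Exactly one
irreducible factor of $h_0$ vanishes at $a$. By convexity the tangent
hyperplane at $a$ supports $\Lambda$, so $\nabla h_0(a)\cdot e>0$.

The following curvature statement is essentially in \cite{NS}. We include a
proof.

\begin{lemma}\label{lem:round}
The cone $\overline\Lambda$ contains no line. If
$a\in\partial\Lambda\setminus\{0\}$ and $g(a)=0$, then
\begin{equation}\label{eq:round}
\frac{d^2}{ds^2}\,g(a+sv)\Big|_{s=0}<0
\end{equation}
for all $v\in\R^n\setminus\R a$ with $\nabla g(a)\cdot v=0$.
\end{lemma}

\begin{proof}
Suppose that $\pm v\in\overline\Lambda$ with $v\ne0$. Then $e+sv\in\Lambda$
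for all real $s$. So the real-rooted polynomial $h_0(e+sv)$ has no zeros, and
is constant. Hence $h_0(v+te)=t^{\deg h_0}$. As $\deg h_0\ge2$, we get
$v\in\partial\Lambda$ and $\nabla h_0(v)\cdot e=0$, which is impossible.

The derivative in \eqref{eq:round} is at most $0$, because the tangent
hyperplane misses $\Lambda$. Suppose that it equals $0$. If
$g(a+sv)\equiv0$, then the set of real $s$ with $a+sv\in\partial\Lambda$ is
nonempty, open and closed, so $\overline\Lambda$ contains a line. Otherwise
$g(a+sv)=cs^k+\cdots$ with $c\ne0$ and $k\ge3$. For $\varepsilon>0$ the
polynomials
\[
s\mapsto\varepsilon^{-k}g(a+\varepsilon^ke+\varepsilon sv)
\]
have only real zeros, since $a+\varepsilon^ke\in\Lambda$. They converge as
$\varepsilon\to0$ to $\nabla g(a)\cdot e+cs^k$, which has a nonreal zero.
This contradicts Hurwitz's theorem.
\end{proof}

Let $a$ be as in the lemma. By \eqref{eq:round}, no real line through $[a]$
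lies in $X$. This has two consequences. First, $a$ is good, by Hurwitz's
theorem. Every other nonzero point of $\overline\Lambda$ is either of the
same kind or lies in the cone of $g$, so all of
$\overline\Lambda\setminus\{0\}$ is good. Second,
\begin{equation}\label{eq:exposed}
\nabla g(a)\cdot v>0\quad\text{for all } v\in\overline\Lambda\setminus\R a,
\end{equation}
since otherwise the segment from $a$ to $v$ would lie in $\partial\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:lax}(2)]
Let $C$ consist of $e$ and the unit vectors in $\partial\Lambda$. Split it
into $C^0=C\cap\{g=0\}$ and $C^1=C\setminus C^0$. Both sets are compact,
because exactly one factor of $h_0$ vanishes at each nonzero boundary point.
For $a\in C^0$, let $y_a$ be the unique point of $Y$ over $[a]$. Define
\[
\rho(a,y)=\dist(y,y_a)^2\ \text{ for } a\in C^0,\qquad
\rho(a,y)=1\ \text{ for } a\in C^1.
\]
We check the two hypotheses of Proposition \ref{prop:patch}.

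For a global solution $u$ and $a\in C^0$, we have
$u\cdot a=b^*A(a)b/f_0$, and $A(a)b(y_a)=0$ by \eqref{eq:null}. Therefore
\begin{equation}\label{eq:double}
u\cdot a\text{ vanishes at $y_a$ together with its gradient.}
\end{equation}
Its second derivatives are bounded uniformly in $a$, so hypothesis (1) holds.

For hypothesis (2), first let $y$ be different from all the points $y_a$. The
convex hull of $C$ is a compact subset of $\overline\Lambda\setminus\{0\}$,
since $\overline\Lambda$ contains no line. Each of its points $v$ is good and
satisfies $[v]\ne\pi(y)$. So Lemma \ref{lem:good} and Proposition
\ref{prop:local}(2) apply. As $\rho$ is bounded, a multiple of the resulting
solution will do.

Now let $y=y_a$. Choose a basis $a,e,v_1,\dots,v_{n-2}$ of $\R^n$ with
$\nabla g(a)\cdot v_l=0$. In the coordinates $[a+\lambda e+\sum x_lv_l]$, the
hypersurface $X$ is the graph of a real germ
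\[
\lambda=\psi(x)=\tfrac12\,x\cdot Qx+O(|x|^3),
\]
and $Q$ is positive definite by \eqref{eq:round}. Write
$x=\xi+\sqrt{-1}\,\eta$, and set
\[
c(x)=\Re\int_0^1\nabla\psi(\xi+\sqrt{-1}\,s\eta)\,ds=Q\xi+O(|x|^2).
\]
Then $\Im\psi=c\cdot\eta$. So \eqref{eq:u}, with $v=e$, defines a local
solution. Its value at $y_a$ is a positive multiple of $\nabla g(a)$, and
\[
u\cdot a=c\cdot\xi-\Re\psi
=\tfrac12\,\xi\cdot Q\xi+\tfrac12\,\eta\cdot Q\eta+O(|x|^3).
\]
By Proposition \ref{prop:local}(1), some global solution $u$ has the same two
properties.

For $a'\in C^0$ near $a$, the real Hessian of $u\cdot a'$ is uniformly
positive definite on a fixed coordinate ball about $y_a$. By
\eqref{eq:double} and Taylor's theorem,
$u\cdot a'\ge\varepsilon\rho(a',\cdot)$ on that ball, for some
$\varepsilon>0$. For the remaining $a'\in C$, \eqref{eq:exposed} and
compactness give a uniform positive lower bound for $u\cdot a'$ near $y_a$.
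After rescaling $u$, hypothesis (2) holds.

Proposition \ref{prop:patch} now gives a global solution with
$u\cdot a\ge\frac12\rho(a,\cdot)$ for all $a\in C$. Let $A^{(N)}$ be its
pencil after the numerators and denominator are multiplied by $|\zeta|^{2N}$.

If $a\in C^1$, then by Proposition \ref{prop:Q}(1) some $A^{(N)}$ is positive
definite at $a$, and hence near $a$. If $a\in C^0$, then by \eqref{eq:null}
and Proposition \ref{prop:Q}(2), all but one of the eigenvalues of some
$A^{(N)}(a)$ are positive. The same is true of $A^{(N)}(a')$ for $a'$ near
$a$. For $a'\in C^0$ the remaining eigenvalue is zero, by \eqref{eq:null}.

Thus each $a\in C$ has a neighborhood in $C$ on which some $A^{(N)}$ is
positive semidefinite. This persists when $N$ increases. By compactness, a
single $A^{(N)}$ is positive semidefinite on $C$ and positive definite at
$e$. Since $\overline\Lambda$ contains no line, it is the convex cone
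generated by $C$. So $A^{(N)}\ge0$ on $\overline\Lambda$.
\end{proof}

\section{Conclusions and Commentary}

\subsection{Zeros on the faces?}
We do not know whether Theorem \ref{thm:det} holds for every stable
polynomial. Suppose that $p$ vanishes on a coordinate circle in the variable
$z_j$. Then that direction no longer gives admissible coordinates, and
\eqref{eq:system} forces $u_j$ to vanish over the corresponding disk. One
would need a divisor like $S_0$ for each variable, and our construction does
not supply it. For a similar reason, we make no claim about the conclusion of
Theorem \ref{thm:lax}(2) for cones with singular boundary.

\subsection{The size of the multiplier}
The proofs give no estimate for the sizes of $K$ and $A$. A bound in Theorem
\ref{thm:det} depending only on $d$ and the degree of $p$ would settle the
previous question, since one could then apply the theorem to $p(rz)$ and let
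$r\nearrow1$. In two variables, the degree bounds provided by
Bernstein--Szeg\H{o} measures are what allow the corresponding limit in
\cite{Knese}.

\end{document}
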